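\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,mathpazo,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf The Optimal Constant in the Grothendieck Theorem\\ for Completely Bounded Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every jointly completely bounded bilinear form $u$ on a pair of $C^*$-algebras splits as $u=u_1+u_2$ with $\|u_1\|_{cb}+\|u_2^t\|_{cb}\le\frac{\pi}{2}\|u\|_{jcb}$, and that $\pi/2$ is the best possible constant. This improves the constant $2$ of Haagerup and Musat~\cite{HM08} and Regev and Vidick~\cite{RV14}. It also determines the worst-case ratio between the entangled bias of a quantum XOR game and its semidefinite relaxation.
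\end{abstract}

\section{Introduction}

Grothendieck's theorem~\cite{Gro53} has been carried over to the non-commutative setting in two stages. Bounded bilinear forms on $C^*$-algebras were treated by Pisier~\cite{Pis78} and Haagerup~\cite{Haa85}. The version for jointly completely bounded forms, conjectured in~\cite{ER91,Ble92}, was established by Pisier and Shlyakhtenko~\cite{PS02} under an exactness assumption, and by Haagerup and Musat~\cite{HM08} for all $C^*$-algebras. Regev and Vidick~\cite{RV14} then found an elementary and quantitative proof. The survey~\cite{Pis12} gives a full account.

To state that version, let $u:\cA\times\cB\to\C$ be a bilinear form on $C^*$-algebras. Consider finite sequences $(x_i)_i$ in $\cA$ and $(y_i)_i$ in $\cB$, and positive reals $(t_i)_i$, $\alpha$, $\beta$ such that
\begin{equation}\label{eq:cons}
\Big\|\sum_i x_ix_i^*\Big\|,\ \Big\|\sum_i y_i^*y_i\Big\|\,\le\,\alpha
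\qquad\text{and}\qquad
\Big\|\sum_i t_i^2\,x_i^*x_i\Big\|,\ \Big\|\sum_i t_i^{-2}\,y_iy_i^*\Big\|\,\le\,\beta .
\end{equation}
The inequality proved in~\cite{HM08} and in~\cite[Corollary 4]{RV14} is equivalent to\footnote{Rescaling $(x_i,y_i,t_i)$ to $(\lambda x_i,\lambda^{-1}y_i,\mu t_i)$ shows that it makes no difference whether one bounds both norms of each pair in~\eqref{eq:cons} or only their geometric mean.}
\begin{equation}\label{eq:hm}
\Big|\sum_i u(x_i,y_i)\Big|\,\le\,(\alpha+\beta)\,\|u\|_{jcb}.
\end{equation}
By duality, the case $\alpha=\beta$ is Blecher's conjecture: $u=u_1+u_2$ with $\|u_1\|_{cb}+\|u_2^t\|_{cb}\le K\|u\|_{jcb}$, where $K=2$. The same constant measures how well a semidefinite program approximates the entangled bias of quantum XOR games~\cite{RV15}. An example in~\cite{RV15} gives a lower bound on $K$ slightly above $1$, and finding the optimal value is Open Problem~3.4 in the survey of Palazuelos and Vidick~\cite{PV16}. We know of no earlier upper bound below $2$.

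In this note we solve this problem, and we strengthen~\eqref{eq:hm} for all $\alpha,\beta>0$. Let $d\sigma(s)=\frac1{2\pi}\sqrt{4-s^2}\,ds$ be the semicircle law on $[-2,2]$, and set
\begin{equation}\label{eq:gamma}
\Gamma(\alpha,\beta)\,:=\,\Big(\int\frac{d\sigma(s)}{\sqrt{(\alpha+\beta)^2-\alpha\beta s^2}}\Big)^{-1}.
\end{equation}
Then $\Gamma(\alpha,\beta)<\alpha+\beta$ and $\Gamma(1,1)=\pi/2$. The norms in the following statement are recalled in Section~\ref{sec:main}.

\begin{theorem}\label{thm:main}
Let $u:\cA\times\cB\to\C$ be a bilinear form on $C^*$-algebras. Whenever~\eqref{eq:cons} holds,
\begin{equation}\label{eq:main}
\Big|\sum_i u(x_i,y_i)\Big|\,\le\,\Gamma(\alpha,\beta)\,\|u\|_{jcb}.
\end{equation}
If all $t_i$ equal $1$, then $\|u\|_{jcb}$ can be replaced by the smaller norm $\|u\|_{tb}$. Moreover, for $\alpha=\beta=1$ the constant $\pi/2$ in~\eqref{eq:main} is optimal, even when all $t_i$ equal $1$.
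\end{theorem}

The right-hand side of~\eqref{eq:hm} cannot be multiplied by a fixed number less than $1$~\cite[Proposition 3.3]{HM08}. This agrees with the theorem, since $\Gamma(\alpha,\beta)\to\alpha$ as $\beta\to0$. We do not know whether $\Gamma(\alpha,\beta)$ is optimal when $\alpha\ne\beta$.

The proof of~\eqref{eq:main} first removes the weights $t_i$ by the transformation of~\cite[Theorem 1]{RV14}. Along the way we show that a different choice of state squares the error term of that theorem. We then tensor the $x_i$ and $y_i$ with matrices approximating a free circular family, as in~\cite{JP95} and~\cite[Section 16]{Pis12}. The new step turns the resulting sums into contractions, using two functions whose non-linear contributions cancel exactly. Cancelling such terms is an idea that goes back to Krivine~\cite{Kri79}, and it appears in a non-commutative form in~\cite{NRV14}.

The extremal example is a free analogue of K\"onig's bilinear form~\cite{Kon01}, which multiplies Hermite polynomials of degree $k$ by $\sin(k\pi/2)$. K\"onig conjectured that the norm of his form does not grow with the number of Gaussian variables. This would have determined the real Grothendieck constant, but it was disproved in~\cite{BMMN13}. We show that with free semicircular variables the jointly completely bounded norm stays at most $2/\pi$, however many variables there are. No commutative example could serve, since the complex Grothendieck constant is less than $1.405$~\cite{Haa87}.

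\paragraph{Organization of the paper.} Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:cor} we deduce the optimal decomposition of a form (Section~\ref{sec:dec}) and the optimal ratio for quantum XOR games (Section~\ref{sec:games}). Two auxiliary facts used in Section~\ref{sec:cor} are proved in Appendix~\ref{app}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We begin with notation; see~\cite{Pis03} for operator spaces and~\cite{NS06} for free probability. Inner products are linear in the second variable. We write $\Tr$ and $\tr$ for the usual and the normalized trace on matrices, and $e_{kl}$ for the matrix units.

\paragraph{Norms on bilinear forms.} For $a\in M_d(\cA)$ and $b\in M_d(\cB)$ let
$$u_d(a,b):=\sum_{k,l,k',l'}u(a_{kl},b_{k'l'})\,e_{kl}\otimes e_{k'l'},$$
and let $u_d^\Phi(a,b):=\langle\Phi,u_d(a,b)\Phi\rangle$ for a unit vector $\Phi\in\C^d\otimes\C^d$. The vector $\Psi=d^{-1/2}\sum_k e_k\otimes e_k$ gives $u_d^\Psi(a,b)=d^{-1}\sum_{k,l}u(a_{kl},b_{kl})$. The jointly completely bounded and tracially bounded norms are
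$$\|u\|_{jcb}:=\sup_d\|u_d\|\qquad\text{and}\qquad\|u\|_{tb}:=\sup_d\|u_d^\Psi\|.$$
Thus $\|u\|\le\|u\|_{tb}\le\|u\|_{jcb}$. Since $(u_d^\Phi)_N^\Psi=u_{dN}^{\Phi\otimes\Psi}$, we also have $\|u_d^\Phi\|_{tb}\le\|u\|_{jcb}$.

\paragraph{Fock space.} Let $\cF_n=\bigoplus_{k\ge0}(\C^n)^{\otimes k}$, with vacuum vector $\Omega$ and vacuum state $\tau(z)=\langle\Omega,z\Omega\rangle$. Let $P_k$ be the projection onto tensors of degree $k$. The creation operators $\ell(h):\xi\mapsto h\otimes\xi$ satisfy $\ell(h)^*\ell(h')=\langle h,h'\rangle\Id$ and $\ell(h)^*\Omega=0$. For $s(h):=\ell(h)+\ell(h)^*$, with $h\in\C^n$, these relations give Wick's formula
\begin{equation}\label{eq:wick}
\tau\big(s(h_1)\cdots s(h_m)\big)=\sum_\pi\ \prod_{\{p<q\}\in\pi}\langle h_p,h_q\rangle,
\end{equation}
where $\pi$ ranges over the non-crossing pairings of $\{1,\dots,m\}$.

Write $\ell_j=\ell(e_j)$. The operators $s_j=s(e_j)$ on $\cF_n$ form a \emph{semicircular family}, and the operators $c_j=\ell_j+\ell_{n+j}^*$ on $\cF_{2n}$ form a \emph{circular family}. By Voiculescu's theorem~\cite{Voi91}, each family has a \emph{matrix model}: a sequence of $n$-tuples in $M_N$, bounded uniformly in $N$, whose joint $*$-moments under $\tr$ converge to those of the family under $\tau$. Typical Gaussian matrices have this property, and they can be taken Hermitian in the semicircular case.

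\subsection{Removing the weights}

Theorem~1 of~\cite{RV14} is the following lemma without the square in~\eqref{eq:weights}, and either version suffices for~\eqref{eq:main}. We keep the ``line'' matrices of~\cite{RV14}, but multiply the embezzlement state of~\cite{vDH03} by a sine profile. Such a profile already occurs in the non-universal embezzlement scheme of~\cite{LTW13} (see also~\cite{LW14}).

\begin{lemma}\label{lem:weights}
For each $d\ge2$ there is a unit vector $\Phi\in\C^d\otimes\C^d$ with the following property. If $(x_i,y_i,t_i)_i$ satisfies~\eqref{eq:cons}, then there are finitely many $\tilde x_j\in M_d(\cA)$ and $\tilde y_j\in M_d(\cB)$ such that $(\tilde x_j,\tilde y_j,1)_j$ satisfies~\eqref{eq:cons} and
\begin{equation}\label{eq:weights}
\Big|\sum_j u_d^\Phi(\tilde x_j,\tilde y_j)-\sum_i u(x_i,y_i)\Big|\,\le\,C\sum_i\Big(\frac{1+|\ln t_i|}{\ln d}\Big)^2|u(x_i,y_i)|,
\end{equation}
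with $C$ a universal constant.
\end{lemma}

\begin{proof}
For $1\le k,l\le d$ let $m_{kl}(t)$ be the length of $[k-1,k)\cap[(l-1)t^2,lt^2)$, and put
$$\tilde x_{ikl}:=m_{kl}(t_i)^{1/2}\,x_i\otimes e_{kl},\qquad \tilde y_{ikl}:=t_i^{-1}m_{kl}(t_i)^{1/2}\,y_i\otimes e_{kl}.$$
Since $\sum_l m_{kl}(t)\le1$ and $\sum_k m_{kl}(t)\le t^2$, none of the four norms in~\eqref{eq:cons} increases.

Let $\Phi=\sum_k z_k\,e_k\otimes e_k$ for a unit vector $z\in\R^d$, and let $Z=\sum_k z_k1_{[k-1,k)}\in L_2(0,\infty)$. Let $D_t$ be the unitary $(D_tF)(r)=t^{-1}F(r/t^2)$. Then $\sum_{k,l}u_d^\Phi(\tilde x_{ikl},\tilde y_{ikl})=\theta(t_i)u(x_i,y_i)$, where
$$\theta(t)=t^{-1}\sum_{k,l}m_{kl}(t)z_kz_l=\langle Z,D_tZ\rangle=1-\tfrac12\|Z-D_tZ\|_2^2 .$$

It remains to choose $Z$. Let $L=\ln d$, and let $\psi(x)=\sqrt{2/L}\,\sin(\pi x/L)$ on $[0,L]$ and $\psi=0$ elsewhere. The function $F(r)=r^{-1/2}\psi(\ln r)$ has norm $1$ and is supported on $[1,d]$, and
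$$\|F-D_tF\|_2=\|\psi-\psi(\cdot-2\ln t)\|_2\le2|\ln t|\,\|\psi'\|_2=2\pi|\ln t|/L .$$
With $c=\pi\sqrt2\,L^{-3/2}$ we have $|\psi'(x)|\le c$ and $|\psi(x)|\le cx$ for $x\ge0$, so
$$\|F'\|_2^2=\int_0^L e^{-2x}(\psi'-\psi/2)^2\,dx\le c^2\int_0^\infty e^{-2x}(1+x/2)^2\,dx\le c^2 .$$
Let $F_0$ be obtained by averaging $F$ over each interval $[k-1,k)$, and take $Z=F_0/\|F_0\|_2$. Poincar\'e's inequality gives $\|Z-F\|_2\le2\|F_0-F\|_2\le2c$. Hence $\|Z-D_tZ\|_2\le2\pi|\ln t|/L+4c$, which implies~\eqref{eq:weights}.
\end{proof}

Using Lemma~\ref{lem:weights} in the proof of~\cite[Corollary 4]{RV14} lowers the exponent in the dimension bound given there from $C/\eps$ to $C/\sqrt\eps$.

\subsection{The upper bound}

We now treat the case $t_i=1$. The first step turns the constraints into equalities.

\begin{claim}\label{clm:pad}
To prove $|\sum_i u(x_i,y_i)|\le\Gamma(\alpha,\beta)\|u\|_{tb}$ under~\eqref{eq:cons} with $t_i=1$, it suffices to do so when $\cA,\cB$ are unital and
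\begin{equation}\label{eq:exact}
\sum_i x_ix_i^*=\alpha\,\Id,\quad\sum_i x_i^*x_i=\beta\,\Id,\quad\sum_i y_iy_i^*=\beta\,\Id,\quad\sum_i y_i^*y_i=\alpha\,\Id .
\end{equation}
\end{claim}

\begin{proof}
Composing $u$ with complete contractions does not increase $\|u\|_{tb}$. We may therefore pass to the unitizations, using the forms $u(eae,fbf)$ with $e,f$ running through approximate units. Since $\Gamma$ is homogeneous, we may also assume that the inequalities in~\eqref{eq:cons} are strict. Then $P=\alpha\Id-\sum_i x_ix_i^*$ and $Q=\beta\Id-\sum_i x_i^*x_i$ are positive and invertible. For a large integer $m$, both
$$D=\frac{Q-P/m}{1-m^{-2}}\qquad\text{and}\qquad D'=\frac{P-Q/m}{1-m^{-2}}$$
are positive. Let $w_1,\dots,w_m$ be isometries of a Hilbert space $\mathcal H$ with $\sum_j w_jw_j^*=\Id$. Replace $\cA$ by $\cA\otimes_{\min}B(\mathcal H)$, and extend $u$ by applying a state to the second factor. Append the elements $(D/m)^{1/2}\otimes w_j$ and $(D'/m)^{1/2}\otimes w_j^*$ to the sequence $(x_i\otimes\Id)_i$, pairing each with $y=0$. This adds $D/m+D'=P$ to $\sum x_ix_i^*$ and $D+D'/m=Q$ to $\sum x_i^*x_i$, and leaves $\sum u(x_i,y_i)$ unchanged. Finally, do the same in $\cB$.
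\end{proof}

For an operator $X$ and a continuous function $f:[0,\infty)\to\C$ we write
$$f[X]:=f(XX^*)X\qquad\text{and}\qquad\langle f\rangle:=\int f\big(\alpha+\beta+\sqrt{\alpha\beta}\,s\big)\,d\sigma(s).$$
Let $(G_1,\dots,G_n)$ be a matrix model of a circular family, with the dependence on $N$ suppressed. Let $E_N=\Id\otimes\tr:\cA\otimes M_N\to\cA$.

\begin{claim}\label{clm:circ}
Suppose that $x_1,\dots,x_n$ satisfy~\eqref{eq:exact}, and let $X_N=\sum_i x_i\otimes G_i$. For every continuous $f$ the following limits hold in norm as $N\to\infty$:
\begin{gather*}
E_N\big((\Id\otimes G_i^*)f[X_N]\big)\to\langle f\rangle\,x_i,\\
E_N\big(f[X_N]^*f[X_N]\big)\to\beta\langle|f|^2\rangle\Id,\qquad E_N\big(f[X_N]f[X_N]^*\big)\to\alpha\langle|f|^2\rangle\Id .
\end{gather*}
\end{claim}

\begin{proof}
The $X_N$ are uniformly bounded. Approximating $f$ by polynomials shows that the limits exist, and that they are obtained by replacing $G_i$ with $c_i$, $\tr$ with $\tau$, and $X_N$ with
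$$X=\sum_i x_i\otimes c_i=\sqrt\beta\,S+\sqrt\alpha\,T^*,\qquad S=\beta^{-1/2}\sum_i x_i\otimes\ell_i,\quad T=\alpha^{-1/2}\sum_i x_i^*\otimes\ell_{n+i}.$$
By~\eqref{eq:exact}, $S$ and $T$ are isometries. Represent $\cA$ faithfully on a Hilbert space and let $\iota:\xi\mapsto\xi\otimes\Omega$, so that $(\Id\otimes\tau)(z)=\iota^*z\iota$. For $m\ge0$ the isometry $v_m=(ST)^mS\iota$ takes values in degree $2m+1$, so the $v_m$ have orthogonal ranges. From $T^*\iota=0$ and $XX^*=\alpha\Id+\beta SS^*+\sqrt{\alpha\beta}(ST+T^*S^*)$ we get
$$X\iota=\sqrt\beta\,v_0,\qquad XX^*v_m=(\alpha+\beta)v_m+\sqrt{\alpha\beta}\,(v_{m+1}+v_{m-1}),\qquad v_{-1}:=0 .$$
The sum of the unilateral shift and its adjoint has spectral measure $\sigma$ at the first basis vector. Hence $f[X]\iota=\sqrt\beta\sum_m f_mv_m$ for scalars $f_m$ with $f_0=\langle f\rangle$ and $\sum_m|f_m|^2=\langle|f|^2\rangle$. This gives the second limit. It also gives the first, since $(\Id\otimes c_i)\iota$ takes values in degree $1$ and $\sqrt\beta\,\iota^*(\Id\otimes c_i^*)v_0=x_i$. For the third, note that $f[X]^*=\bar f[X^*]$ and exchange $(S,\beta)$ with $(T,\alpha)$.
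\end{proof}

To discard a vanishing error term we use Haagerup's inequality~\cite{Haa85}. It states that for any bounded form on $C^*$-algebras,
$$\Big|\sum_j u(a_j,b_j)\Big|\le\|u\|\Big(\Big\|\sum_j a_ja_j^*\Big\|+\Big\|\sum_j a_j^*a_j\Big\|\Big)^{1/2}\Big(\Big\|\sum_j b_jb_j^*\Big\|+\Big\|\sum_j b_j^*b_j\Big\|\Big)^{1/2}.$$
Applied to the entries of $a\in M_N(\cA)$ and $b\in M_N(\cB)$, it reads
\begin{equation}\label{eq:nc}
|u_N^\Psi(a,b)|\le\|u\|\,\nu(a)\nu(b),\qquad\text{where }\ \nu(a)^2:=\|E_N(aa^*)\|+\|E_N(a^*a)\|.
\end{equation}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:main}]
Assume first that $t_i=1$ and $\|u\|_{tb}<\infty$. By Claim~\ref{clm:pad} we may assume~\eqref{eq:exact}. Let $X_N=\sum_i x_i\otimes G_i$ and $Y_N=\sum_i y_i\otimes\overline{G_i}$. The conjugate matrices also form a matrix model of a circular family, and $\langle f\rangle$ is symmetric in $\alpha,\beta$. So Claim~\ref{clm:circ} applies to $Y_N$, with $\alpha$ and $\beta$ exchanged. Since $u_N^\Psi(a,Y_N)=\sum_i u(E_N((\Id\otimes G_i^*)a),y_i)$, and symmetrically in the other variable,
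\begin{equation}\label{eq:linear}
\lim_N u_N^\Psi(f[X_N],Y_N)=\lim_N u_N^\Psi(X_N,f[Y_N])=\langle f\rangle\sum_i u(x_i,y_i).
\end{equation}

Let $R=\sqrt{2(\alpha+\beta)}$, fix $M>0$, and define continuous functions on $[0,\infty)$ by
$$g(r)=\min\{R^{-1},r^{-1/2}\},\qquad h(r)=\min\big\{M,(r^{-1}-R^{-2})_+^{1/2}\big\}.$$
As $r(g(r)^2+h(r)^2)\le1$, the elements $a_\pm=(g\pm\ii h)[X_N]$ and $b_\pm=(g\pm\ii h)[Y_N]$ are contractions. Therefore
\begin{equation}\label{eq:cancel}
\big|u_N^\Psi(g[X_N],h[Y_N])+u_N^\Psi(h[X_N],g[Y_N])\big|=\tfrac12\big|u_N^\Psi(a_+,b_+)-u_N^\Psi(a_-,b_-)\big|\le\|u\|_{tb}.
\end{equation}
The function $g$ equals $R^{-1}$ on $[0,R^2]$, and $\alpha+\beta+2\sqrt{\alpha\beta}\le R^2$, so $\langle|g-R^{-1}|^2\rangle=0$. Claim~\ref{clm:circ} then gives $\nu(g[X_N]-X_N/R)\to0$, and likewise for $Y_N$. By~\eqref{eq:nc} and~\eqref{eq:linear}, the limit of~\eqref{eq:cancel} is
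$$\frac{2\langle h\rangle}{R}\,\Big|\sum_i u(x_i,y_i)\Big|\le\|u\|_{tb}.$$
Put $r_\pm=\alpha+\beta\pm\sqrt{\alpha\beta}\,s$, so that $r_++r_-=R^2$. As $M\to\infty$, monotone convergence and the symmetry of $\sigma$ give
$$\frac{2\langle h\rangle}{R}\to\frac2{R^2}\int\sqrt{\frac{r_-}{r_+}}\,d\sigma=\frac1{R^2}\int\frac{r_-+r_+}{\sqrt{r_+r_-}}\,d\sigma=\frac1{\Gamma(\alpha,\beta)}.$$
This proves the statement for $t_i=1$. For general $t_i$, apply it to the form $u_d^\Phi$ and the sequences of Lemma~\ref{lem:weights}, use $\|u_d^\Phi\|_{tb}\le\|u\|_{jcb}$, and let $d\to\infty$.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

Let $\cS$ be the unital $C^*$-algebra generated by a semicircular family $s_1,\dots,s_n$. The state $\tau$ is a faithful trace on $\cS$ and on its weak closure $\cS''$, though it is not a trace on $B(\cF_n)$. Define
$$W:=\sum_{k\ge0}\ii^kP_k\qquad\text{and}\qquad H:=\sum_{k\ge0}\sin(k\pi/2)\,P_k .$$
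Our example is the form
\begin{equation}\label{eq:form}
u:\cS\times\cS^{op}\to\C,\qquad u(a,b):=\langle b^*\Omega,Ha\Omega\rangle .
\end{equation}
We will show that $\|u\|_{jcb}\le2/\pi$ for every $n$.

The map $a\mapsto a\Omega$ identifies the polynomials of degree at most $k$ in the $s_j$ with the range of $P_0+\dots+P_k$. So for each polynomial $a$ there is a unique polynomial $\hat a$ with $\hat a\Omega=Ha\Omega$, and $u(a,b)=\tau(\hat ab)$. The anti-unitary $a\Omega\mapsto a^*\Omega$ preserves these ranges, hence commutes with each $P_k$. Thus $a\mapsto\hat a$ commutes with taking adjoints.

Call $a\in\cS$ \emph{odd} if $W^2aW^2=-a$. The odd elements are the limits of linear combinations of monomials of odd degree, and $\hat a$ is always odd. Finally, write $a':=WaW^*$, so that $s_j'=s(\ii e_j)$. Since $W=\ii H$ on tensors of odd degree,
\begin{equation}\label{eq:twist}
a'\Omega=\ii\,\hat a\Omega\qquad\text{for every odd polynomial }a .
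\end{equation}
These notions extend entrywise to matrices. We write $\varphi=\Tr\otimes\tau$ on $M_d\otimes B(\cF_n)$, and $\|z\|_1=\varphi(|z|)$ for $z\in M_d(\cS'')$. The Hilbert--Schmidt norm is denoted $\|\cdot\|_2$.

The proof rests on the following identity, which is where freeness is used.

\begin{claim}\label{clm:four}
Let $U,b\in M_d(\cS)$ be odd, and let $V=b'$. Then $\varphi(UVUV)+\varphi(VUVU)=0$.
\end{claim}

\begin{proof}
By continuity we may assume that $U$ and $b$ are sums of odd monomials with coefficients in $M_d$. Expand $2\varphi(UVUV)+2\varphi(VUVU)$ and use the cyclicity of $\Tr$ on the coefficients. It then suffices to show, for monomials $a_1,b_1,a_2,b_2$ of odd degree, that
\begin{equation}\label{eq:four}
\tau(a_1b_1'a_2b_2')+\tau(b_1'a_2b_2'a_1)+\tau(a_2b_2'a_1b_1')+\tau(b_2'a_1b_1'a_2)=0 .
\end{equation}
The four words are rotations of one another, so~\eqref{eq:wick} expresses the four terms as sums over the same non-crossing pairings of their letters. Fix such a pairing. Let $p$ be the number of pairs joining $a_1$ to $a_2$, and $q$ the number joining $b_1'$ to $b_2'$. A pair of the first kind would cross a pair of the second kind, so $p=0$ or $q=0$.

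Call a pair \emph{mixed} if it joins a letter $s_j$ to a letter $s_k'$. Its weight in~\eqref{eq:wick} is $\pm\ii\delta_{jk}$, and changes sign when the order of the two letters is reversed. The weights of the other pairs do not depend on the order. Moving $a_1$ from the front of the word to the back reverses exactly those pairs that have one letter in $a_1$ and one outside. Since $a_1$ has odd length, the number of mixed pairs among them is congruent to $p+1$ modulo $2$. So this move multiplies the weight of the pairing by $\gamma=(-1)^{p+1}$. The same holds for $a_2$, and for $b_1'$ or $b_2'$ the factor is $\delta=(-1)^{q+1}$. The total contribution of the pairing to~\eqref{eq:four} is thus a multiple of
$$1+\gamma+\gamma\delta+\gamma^2\delta=(1+\gamma)(1+\delta),$$
which vanishes because $p=0$ or $q=0$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $a\in M_d(\cS)$ be a self-adjoint odd matrix of polynomials with $\|a\|\le1$. Let $\rho\in M_d$ be positive definite, and let $T=\rho^{1/2}\hat a\rho^{1/2}$. Then
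$$\varphi(\rho|T|)\le\frac2\pi\Tr(\rho^2).$$
\end{lemma}

\begin{proof}
Consider the self-adjoint operators
$$V=\rho^{1/2}a'\rho^{1/2},\qquad U=T(1+T^2)^{-1},\qquad Y=T^2(1+T^2)^{-1}.$$
Here $U$ is odd, $UT=Y$ and $U^2+Y^2=Y$. Let $\iota:\C^d\to\C^d\otimes\cF_n$ be the isometry $\xi\mapsto\xi\otimes\Omega$. It commutes with scalar matrices, and $\varphi(z)=\Tr(\iota^*z\iota)$. Put $y=\iota^*Y\iota\ge0$ and $\eta=\ii VU\iota$. By~\eqref{eq:twist} we have $V\iota=\ii T\iota$, and therefore
$$\iota^*\eta=\iota^*TU\iota=y\qquad\text{and}\qquad Y\iota=-\ii UV\iota .$$
The second equality gives $\Tr(\eta^*Y\iota)=-\varphi(UVUV)$. The complex conjugate of $\varphi(UVUV)$ is $\varphi(VUVU)$, so this number has real part $0$ by Claim~\ref{clm:four}. With $\kappa=\rho^{-1/2}+\rho^{1/2}$ we obtain
\begin{align*}
\|\kappa y\|_2^2=\big\|\iota^*(\rho^{-1/2}\eta+\rho^{1/2}Y\iota)\big\|_2^2
&\le\big\|\rho^{-1/2}\eta+\rho^{1/2}Y\iota\big\|_2^2\\
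&=\varphi(UV\rho^{-1}VU)+\varphi(Y\rho Y)\\
&\le\varphi(U\rho U)+\varphi(Y\rho Y)\,=\,\Tr(\rho y).
\end{align*}
The last line uses $V\rho^{-1}V=\rho^{1/2}(a')^2\rho^{1/2}\le\rho$, and then the fact that $\varphi$ is a trace on $M_d(\cS)$. By Cauchy--Schwarz,
$$\Tr(\rho y)\le\|\rho\kappa^{-1}\|_2\,\|\kappa y\|_2\le\|\rho\kappa^{-1}\|_2\,\Tr(\rho y)^{1/2},$$
so $\varphi(\rho Y)=\Tr(\rho y)\le\Tr(\rho^3(1+\rho)^{-2})$. Applying this bound to $\rho/s$ in place of $\rho$ yields
$$\varphi\Big(\rho\,\frac{T^2}{s^2+T^2}\Big)\le\Tr\Big(\frac{\rho^3}{(s+\rho)^2}\Big)\qquad\text{for all }s>0 .$$
The integrals of the two sides over $s\in(0,\infty)$ are $\frac\pi2\varphi(\rho|T|)$ and $\Tr(\rho^2)$.
\end{proof}

Both sides of this estimate carry one more factor of $\rho$ than we want. We remove it by choosing $\rho$ extremal.

\begin{lemma}\label{lem:l1}
For every matrix of polynomials $a\in M_d(\cS)$ and all $\xi,\zeta\in M_d$,
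$$\|\xi\hat a\zeta\|_1\le\frac2\pi\,\|\xi\|_2\,\|a\|\,\|\zeta\|_2 .$$
\end{lemma}

\begin{proof}
Assume $\|a\|=\|\xi\|_2=\|\zeta\|_2=1$. By polar decomposition we may take $\xi,\zeta\ge0$. Replacing $a$ by its odd part $(a-W^2aW^2)/2$ leaves $\hat a$ unchanged and does not increase the norm. Next replace $a$ by $\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$, and both $\xi$ and $\zeta$ by $2^{-1/2}(\xi\oplus\zeta)$. This preserves $\|\xi\hat a\zeta\|_1$. It therefore suffices to show, for a self-adjoint odd contraction $a$, that
$$c:=\max\big\{\|\rho^{1/2}\hat a\rho^{1/2}\|_1:\ \rho\ge0,\ \Tr\rho=1\big\}\le2/\pi .$$
Let $\rho$ attain the maximum. After compressing $a$ to the range of $\rho$, we may assume that $\rho$ is invertible. Let $T=\rho^{1/2}\hat a\rho^{1/2}$. For real $\eps$ near $0$, the definition of $c$ and homogeneity give
$$\varphi\big(\operatorname{sign}(T)(1+\eps\rho)T(1+\eps\rho)\big)\le\big\|(1+\eps\rho)T(1+\eps\rho)\big\|_1\le c\Tr\big((1+\eps\rho)^2\rho\big).$$
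The outer expressions are real polynomials in $\eps$ that agree at $\eps=0$. Their derivatives at $0$ must then agree, which says that $\varphi(\rho|T|)=c\Tr(\rho^2)$. Lemma~\ref{lem:key} now gives $c\le2/\pi$.
\end{proof}

\begin{proof}[Proof of the ``moreover'' part of Theorem~\ref{thm:main}]
Let $u$ be as in~\eqref{eq:form}. Take contractions $a\in M_d(\cS)$ and $b\in M_d(\cS^{op})$, where by density the entries of $a$ may be assumed to be polynomials. The transposed matrix $b^T=(b_{lk})_{k,l}$ is a contraction in $M_d(\cS)$. Identify unit vectors $\xi,\zeta\in\C^d\otimes\C^d$ with their coefficient matrices. Then
$$\langle\xi,u_d(a,b)\zeta\rangle=\sum_{k,l,k',l'}\overline{\xi_{kk'}}\;\tau(\hat a_{kl}b_{k'l'})\,\zeta_{ll'}=\varphi(\xi^*\hat a\,\zeta\,b^T),$$
which has modulus at most $2/\pi$ by Lemma~\ref{lem:l1}. Hence
\begin{equation}\label{eq:twopi}
\|u\|_{jcb}\le2/\pi .
\end{equation}
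On the other hand $u(s_j,s_j)=1$, and the triangle inequality for columns gives
\begin{equation}\label{eq:column}
\Big\|\sum_j s_j^2\Big\|^{1/2}\le\Big\|\sum_j\ell_j^*\ell_j\Big\|^{1/2}+\Big\|\sum_j\ell_j\ell_j^*\Big\|^{1/2}=\sqrt n+1 .
\end{equation}
So $x_j=y_j=s_j/(\sqrt n+1)$ satisfy~\eqref{eq:cons} with $t_j=\alpha=\beta=1$. Their value $\sum_j u(x_j,y_j)=n/(\sqrt n+1)^2$ tends to $1$ as $n\to\infty$.
\end{proof}

\section{Two sharp Grothendieck theorems}\label{sec:cor}

We now restate the case $\alpha=\beta$ of Theorem~\ref{thm:main} in the two settings in which the question of the constant arose.

\paragraph{The symmetrized norm.} Let $\|u\|_{cb}$ be the least $c$ such that
$$\Big|\sum_i u(x_i,y_i)\Big|\le c\,\Big\|\sum_i x_ix_i^*\Big\|^{1/2}\Big\|\sum_i y_i^*y_i\Big\|^{1/2}$$
for all finite sequences. With $u^t(b,a):=u(a,b)$, define
$$\|u\|_{sym}:=\inf\big\{\|u_1\|_{cb}+\|u_2^t\|_{cb}:\ u=u_1+u_2\big\}.$$
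It is standard that $\|u\|_{jcb}=\|u^t\|_{jcb}\le\|u\|_{cb}$ (see~\cite[Section 3]{HM08}), and so $\|u\|_{jcb}\le\|u\|_{sym}$. The next fact is known~\cite{OP99,PS02}, and we recall its proof in Appendix~\ref{app:dual}.

\begin{claim}\label{clm:dual}
$\|u\|_{sym}$ is the supremum of $|\sum_i u(x_i,y_i)|$ over all $(x_i,y_i,t_i)_i$ satisfying~\eqref{eq:cons} with $\alpha=\beta=1$. When it is finite, the infimum defining it is attained.
\end{claim}

\subsection{Forms on \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:dec}

\begin{corollary}\label{cor:dec}
Every jointly completely bounded bilinear form $u$ on a pair of $C^*$-algebras can be written as $u=u_1+u_2$ with
$$\|u_1\|_{cb}+\|u_2^t\|_{cb}\le\frac\pi2\,\|u\|_{jcb}.$$
No smaller constant has this property.
\end{corollary}

\begin{proof}
By Claim~\ref{clm:dual}, both assertions follow from the case $\alpha=\beta=1$ of Theorem~\ref{thm:main}.
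\end{proof}

\subsection{Forms on matrix algebras}\label{sec:games}

A quantum XOR game $G$ is described by a Hermitian matrix $M\in M_N\otimes M_N$ of trace norm at most $1$, or equivalently by the form $u(a,b)=\Tr(M(a\otimes b))$. Its entangled bias is $\omega^*(G)=\|u\|_{jcb}$, and the semidefinite relaxation of the bias is $\omega^{os}(G)=\|u\|_{sym}$; see~\cite[Section 6.3]{RV15}.

\begin{corollary}\label{cor:games}
The supremum of $\omega^{os}(G)/\omega^*(G)$ over all non-zero quantum XOR games is $\pi/2$.
\end{corollary}

To prove this we must move the example of Section~\ref{sec:lower} to matrix algebras. We use the following claim, proved in Appendix~\ref{app:model}. Its point is that the error does not depend on $d$.

\begin{claim}\label{clm:model}
Let $X=(X_1,\dots,X_n)$ be a Hermitian matrix model of $(s_1,\dots,s_n)$. Let $p_1,\dots,p_m\in\cS$ be self-adjoint polynomials with $\tau(p_jp_l)=\delta_{jl}$. There are $\eps_N\to0$ such that, for all $d$ and all $z_1,\dots,z_m\in M_d$,
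$$\Big\|\sum_j z_j\otimes p_j(X)\Big\|_1\le(1+\eps_N)\Big\|\sum_j z_j\otimes p_j\Big\|_1,$$
where the norm on the left is taken with respect to $\Tr\otimes\tr$.
\end{claim}

\begin{proof}[Proof of Corollary~\ref{cor:games}]
The upper bound is Corollary~\ref{cor:dec}. For the lower bound, fix integers $n,k\ge1$ and a real $0<r<1$. Choose self-adjoint polynomials $p_1,\dots,p_m$ such that the $p_j\Omega$ form an orthonormal basis of the range of $P_0+\dots+P_k$. We can arrange that $p_j\Omega$ is homogeneous, of degree $k_j$ say, and that $p_j=s_j$ for $j\le n$. Put $\lambda_j=r^{k_j}\sin(k_j\pi/2)$, and define on $\cS\times\cS^{op}$ the form
$$v(a,b):=\sum_j\lambda_j\,\tau(p_ja)\,\tau(p_jb).$$
Second quantization~\cite{BKS97} provides a unital completely positive map $\Theta:\cS\to\cS$ with $\Theta(a)\Omega=\sum_l r^lP_la\Omega$. With $u$ as in~\eqref{eq:form}, the difference $u(\Theta(a),b)-v(a,b)$ equals $\langle b^*\Omega,Da\Omega\rangle$ for an operator $D$ of norm at most $r^k$. By Cauchy--Schwarz and the trace property of $\tau$, this difference has $cb$ norm at most $r^k$. So~\eqref{eq:twopi} gives $\|v\|_{jcb}\le2/\pi+r^k$. By Kaplansky's density theorem the same bound holds with $\cS''$ in place of $\cS$.

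Take a Hermitian matrix model $X$, and let $q$ be the spectral projection of $\sum_j X_j^2$ for $[0,(\sqrt n+2)^2]$. By~\eqref{eq:column} we have $\tr q\to1$, so $(qX_jq)_j$ is again a matrix model. We may thus assume that $\|\sum_j X_j^2\|\le(\sqrt n+2)^2$. Define on $M_N\times M_N^{op}$ the form
$$w(a,b):=\sum_j\lambda_j\tr(p_j(X)a)\tr(p_j(X)b).$$
After identifying $M_N^{op}$ with $M_N$ by transposition, $w$ is given by a Hermitian matrix. It is therefore a positive multiple of the form of a quantum XOR game.

Let $a\in M_d(M_N)$ be a contraction. By Claim~\ref{clm:model}, the functional
$$\sum_j z_j\otimes p_j\ \mapsto\ (\Tr\otimes\tr)\Big(a\sum_j z_j\otimes p_j(X)\Big)$$
has norm at most $1+\eps_N$ with respect to $\|\cdot\|_1$. By the Hahn--Banach theorem it is represented by some $\tilde a\in M_d(\cS'')$ with $\|\tilde a\|\le1+\eps_N$. This means that $\tau(p_j\tilde a_{ll'})=\tr(p_j(X)a_{ll'})$ for all $j,l,l'$. Given a contraction $b\in M_d(M_N^{op})$, the same argument applied to $(b_{l'l})_{l,l'}$ yields a corresponding $\tilde b\in M_d((\cS'')^{op})$. Then $w_d(a,b)=v_d(\tilde a,\tilde b)$, and so
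$$\|w\|_{jcb}\le(1+\eps_N)^2(2/\pi+r^k).$$
Convergence of moments gives $w(X_j,X_j)\to r$ for $j\le n$. By Claim~\ref{clm:dual}, $\liminf_N\|w\|_{sym}\ge rn/(\sqrt n+2)^2$. To conclude, let $N\to\infty$, then $k\to\infty$, and finally $r\to1$ and $n\to\infty$.
\end{proof}

\appendix

\section{Omitted proofs}\label{app}

\subsection{Duality for the symmetrized norm}\label{app:dual}

\begin{proof}[Proof of Claim~\ref{clm:dual}]
The norm $\|\cdot\|_{cb}$ is dual to the Haagerup norm
$$\|z\|_h=\inf\Big\{\Big\|\sum_i a_ia_i^*\Big\|^{1/2}\Big\|\sum_i b_i^*b_i\Big\|^{1/2}:\ z=\sum_i a_i\otimes b_i\Big\}$$
on $\cA\otimes\cB$, in which the infimum may be restricted to linearly independent families $(a_i)$ and $(b_i)$ (see~\cite[Chapter 5]{Pis03}). Let $z^t\in\cB\otimes\cA$ be the flip of $z$. By the Hahn--Banach theorem, $\|\cdot\|_{sym}$ is dual to $\max\{\|z\|_h,\|z^t\|_h\}$, and its infimum is attained. If~\eqref{eq:cons} holds with $\alpha=\beta=1$, this maximum is at most $1$ for $z=\sum_i x_i\otimes y_i$.

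Conversely, suppose that the maximum is less than $1$. Write $z=\sum_i a_i\otimes b_i=\sum_i\tilde a_i\otimes\tilde b_i$ with linearly independent families such that $\sum a_ia_i^*$, $\sum b_i^*b_i$, $\sum\tilde a_i^*\tilde a_i$ and $\sum\tilde b_i\tilde b_i^*$ all have norm at most $1$. Viewing the families as columns, we have $\tilde a=Ma$ and $\tilde b=(M^T)^{-1}b$ for an invertible scalar matrix $M$. Let $M=U\operatorname{diag}(t_i)V$ be a singular value decomposition, and put $x=Va$ and $y=\overline Vb$. Then $z=\sum_i x_i\otimes y_i$, $(t_ix_i)_i=U^*\tilde a$ and $(t_i^{-1}y_i)_i=U^T\tilde b$. Multiplying a family by a scalar unitary does not change the four sums above, so~\eqref{eq:cons} holds with $\alpha=\beta=1$.
\end{proof}

\subsection{Trace norms in a matrix model}\label{app:model}

\begin{proof}[Proof of Claim~\ref{clm:model}]
Replacing each $z_j$ by $\left(\begin{smallmatrix}0&z_j\\z_j^*&0\end{smallmatrix}\right)$ doubles both norms, so assume that the $z_j$ are Hermitian. Let $\rho=\sum_j|z_j|$, and let $B$ bound both $\sum_j\|p_j\|$ and $\sup_N\sum_j\|p_j(X)\|$. By orthonormality $\|z_l\|_1\le\|p_l\|\,\|\sum_j z_j\otimes p_j\|_1$, so $\Tr\rho\le B\|\sum_j z_j\otimes p_j\|_1$. It therefore suffices to show that the two norms in the claim differ by $o(1)\Tr\rho$, uniformly in $d$ and $(z_j)$.

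Let $Q$ be either of the two operators, and $\varphi$ the corresponding trace. With $f(x)=x^2/(1+x^2)$,
$$\frac\pi2\|Q\|_1=\int_0^\infty\varphi\big(f(Q/s)\big)\,ds .$$
Fix $L\ge1$, and let $e_s$ be the spectral projection of $\rho$ for $[0,Ls]$. Diagonalizing $\rho$ shows that
\begin{equation}\label{eq:scales}
\int_0^\infty\Tr(1-e_s)\,ds=\frac{\Tr\rho}{L},\qquad\int_0^\infty s^{-2}\Tr(e_s\rho^2)\,ds=L\Tr\rho .
\end{equation}
Since $-\rho\le z_j\le\rho$, we also have
\begin{equation}\label{eq:cut}
\|e_sz_je_s\|\le Ls,\qquad\|e_sz_je_s\|_2^2\le\Tr(e_s\rho^2).
\end{equation}

We modify the integral in two steps. First replace $Q/s$ by $Q_s=e_sQe_s/s$. The support of their difference has trace at most $2\Tr(1-e_s)$, so their spectral distribution functions differ by at most this amount. As $f$ has total variation $2$, the integral changes by at most $4\Tr\rho/L$, by~\eqref{eq:scales}.

Next choose a polynomial $g$ with $|g(x)-(1+x^2)^{-1}|\le L^{-2}$ on $[-BL,BL]$, and replace $f(x)$ by $x^2g(x)$. By~\eqref{eq:cut}, $\|Q_s\|\le BL$ and $\varphi(Q_s^2)\le B^2s^{-2}\Tr(e_s\rho^2)$. So the integral changes by at most $B^2\Tr\rho/L$.

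Finally, for $l\ge2$, $\varphi(Q_s^l)$ is a linear combination of the $m^l$ joint moments of order $l$ of the $p_j$, or of the $p_j(X)$. The coefficients are the same in both cases, and by~\eqref{eq:cut} they have modulus at most $L^{l-2}s^{-2}\Tr(e_s\rho^2)$. By~\eqref{eq:scales} and convergence of moments, the two modified integrals differ by at most $\delta_N\Tr\rho$. Here $\delta_N\to0$ for fixed $L$, and $\delta_N$ depends on neither $d$ nor $(z_j)$. The original integrals thus differ by at most $(2(4+B^2)/L+\delta_N)\Tr\rho$. Since $L$ is arbitrary, the claim follows.
\end{proof}

\begin{thebibliography}{BMMN13}

\bibitem[BKS97]{BKS97}
M.~Bo\.zejko, B.~K\"ummerer, and R.~Speicher.
\newblock $q$-Gaussian processes: non-commutative and classical aspects.
\newblock \emph{Comm. Math. Phys.}, 185:129--154, 1997.

\bibitem[Ble92]{Ble92}
D.~P. Blecher.
\newblock Generalizing Grothendieck's program.
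\newblock In \emph{Lecture Notes in Pure and Applied Math.}, volume 136, 1992.

\bibitem[BMMN13]{BMMN13}
M.~Braverman, K.~Makarychev, Y.~Makarychev, and A.~Naor.
\newblock The Grothendieck constant is strictly smaller than Krivine's bound.
\newblock \emph{Forum Math. Pi}, 1:e4, 2013.

\bibitem[ER91]{ER91}
E.~Effros and Z.-J. Ruan.
\newblock A new approach to operator spaces.
\newblock \emph{Canad. Math. Bull.}, 34:329--337, 1991.

\bibitem[Gro53]{Gro53}
A.~Grothendieck.
\newblock R\'esum\'e de la th\'eorie m\'etrique des produits tensoriels topologiques.
\newblock \emph{Bol. Soc. Mat. S\~ao Paulo}, 8:1--79, 1953.

\bibitem[Haa85]{Haa85}
U.~Haagerup.
\newblock The Grothendieck inequality for bilinear forms on $C^*$-algebras.
\newblock \emph{Adv. Math.}, 56:93--116, 1985.

\bibitem[Haa87]{Haa87}
U.~Haagerup.
\newblock A new upper bound for the complex Grothendieck constant.
\newblock \emph{Israel J. Math.}, 60:199--224, 1987.

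\bibitem[HM08]{HM08}
U.~Haagerup and M.~Musat.
\newblock The Effros--Ruan conjecture for bilinear forms on $C^*$-algebras.
\newblock \emph{Invent. Math.}, 174:139--163, 2008. arXiv:0711.1851.

\bibitem[JP95]{JP95}
M.~Junge and G.~Pisier.
\newblock Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$.
\newblock \emph{Geom. Funct. Anal.}, 5:329--363, 1995.

\bibitem[K\"on01]{Kon01}
H.~K\"onig.
\newblock On an extremal problem originating in questions of unconditional convergence.
\newblock In \emph{Recent Progress in Multivariate Approximation}, pages 185--192. Birkh\"auser, 2001.

\bibitem[Kri79]{Kri79}
J.-L. Krivine.
\newblock Constantes de Grothendieck et fonctions de type positif sur les sph\`eres.
\newblock \emph{Adv. Math.}, 31:16--30, 1979.

\bibitem[LTW13]{LTW13}
D.~Leung, B.~Toner, and J.~Watrous.
\newblock Coherent state exchange in multi-prover quantum interactive proof systems.
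\newblock \emph{Chicago J. Theoret. Comput. Sci.}, 2013.

\bibitem[LW14]{LW14}
D.~Leung and B.~Wang.
\newblock Characteristics of universal embezzling families.
\newblock arXiv:1311.6842, 2014.

\bibitem[NRV14]{NRV14}
A.~Naor, O.~Regev, and T.~Vidick.
\newblock Efficient rounding for the noncommutative Grothendieck inequality.
\newblock \emph{Theory Comput.}, 10:257--295, 2014.

\bibitem[NS06]{NS06}
A.~Nica and R.~Speicher.
\newblock \emph{Lectures on the Combinatorics of Free Probability}.
\newblock Cambridge University Press, 2006.

\bibitem[OP99]{OP99}
T.~Oikhberg and G.~Pisier.
\newblock The ``maximal'' tensor product of operator spaces.
\newblock \emph{Proc. Edinburgh Math. Soc.}, 42:267--284, 1999.

\bibitem[Pis78]{Pis78}
G.~Pisier.
\newblock Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants.
\newblock \emph{J. Funct. Anal.}, 29:397--415, 1978.

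\bibitem[Pis03]{Pis03}
G.~Pisier.
\newblock \emph{Introduction to Operator Space Theory}.
\newblock Cambridge University Press, 2003.

\bibitem[Pis12]{Pis12}
G.~Pisier.
\newblock Grothendieck's theorem, past and present.
\newblock \emph{Bull. Amer. Math. Soc.}, 49:237--323, 2012.

\bibitem[PS02]{PS02}
G.~Pisier and D.~Shlyakhtenko.
\newblock Grothendieck's theorem for operator spaces.
\newblock \emph{Invent. Math.}, 150:185--217, 2002.

\bibitem[PV16]{PV16}
C.~Palazuelos and T.~Vidick.
\newblock Survey on nonlocal games and operator space theory.
\newblock \emph{J. Math. Phys.}, 57:015220, 2016. arXiv:1512.00419.

\bibitem[RV14]{RV14}
O.~Regev and T.~Vidick.
\newblock Elementary proofs of Grothendieck theorems for completely bounded norms.
\newblock \emph{J. Operator Theory}, 71:491--505, 2014. arXiv:1206.4025.

\bibitem[RV15]{RV15}
O.~Regev and T.~Vidick.
\newblock Quantum XOR games.
\newblock \emph{ACM Trans. Comput. Theory}, 7(4), 2015. arXiv:1207.4939.

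\bibitem[vDH03]{vDH03}
W.~van Dam and P.~Hayden.
\newblock Universal entanglement transformations without communication.
\newblock \emph{Phys. Rev. A}, 67:060302, 2003.

\end{thebibliography}

\end{document}
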